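\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ii}{\mathrm i}

\begin{document}

\title[An inverse random metric problem]{An inverse random metric problem for the linear wave equation in a causal diamond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether linear waves, sent and recorded near one world line, determine a time-dependent Lorentzian metric in the causal diamond of that line. We prove that they do so almost surely, up to the natural gauge, when an arbitrary smooth metric is multiplied by the exponential of a microlocally isotropic Gaussian field. We deduce the same uniqueness for a residual set of $C^k$ metrics, for every large $k$. The competing metric need not be random, generic, or close to the true one. No analyticity, curvature bound, convexity, or absence of conjugate points is assumed. The proof combines a Born expansion in the high-frequency part of the coefficients, a law of large numbers for a single realization, and the geometry of once-broken light rays.
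\end{abstract}

\maketitle

\section{Introduction}

The wave equation of a Lorentzian metric governs scalar fields in general relativity, sound in a moving fluid, and waves in media that change in time. An observer who probes such a medium can usually emit and listen only in a small region. The most that can be learned is then the causal diamond, the set of events that a signal can reach and return from during the experiment.

Real media also fluctuate at small scales, and these fluctuations are naturally modeled by random fields. They lower the regularity of the coefficients, but they also produce echoes. We show that these echoes determine the geometry through which they travel.

Let $n\ge2$, $T>0$, and let $\Sigma$ be a closed connected $n$-manifold. Let $\omega\subset\Sigma$ be a smooth coordinate ball with center $y_0$, as small as we please. We write $x=(t,y)$ and set
\[
M=(-T-2,T+2)\times\Sigma,\quad U=(-T-1,T+1)\times\omega,\quad \ell=(-T,T)\times\{y_0\}.
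\]
Let $\cG^k(\Sigma)$ be the set of $C^k$ Lorentzian metrics on $\overline M$, of signature $(-,+,\dots,+)$, for which $dt$ is timelike on $\overline M$ and $\partial_t$ is timelike on $\overline U$. It is an open subset of a Banach space, and its elements are globally hyperbolic. We consider
\begin{equation}\label{wave}
\Box_gu=f\quad\text{in }M,\qquad u=0\quad\text{for }t<-T-1,
\end{equation}
where $\Box_g=\operatorname{div}_g\operatorname{grad}_g$. The data are given by the local source-to-solution map $L_gf=u|_U$, where $f\in L^2$ has compact support in $U$. The inverse problem is to determine $g$ in the diamond
\[
D=I^+((-T,y_0))\cap I^-((T,y_0)),
\]
where $I^\pm$ denote the chronological future and past.

There is a natural gauge. If $c>0$ and $\tilde g=c^{4/(n-1)}g$, then
\begin{equation}\label{conf}
\Box_{\tilde g}u=c^{-\frac{n+3}{n-1}}\Big(\Box_g-\frac{\Box_gc}{c}\Big)(cu).
\end{equation}
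Hence a factor with $\Box_gc=0$ cannot be detected from a region where $c=1$. Let $\Sigma'$ be a second closed connected manifold containing the ball $\omega$, and let $g'$ be a metric on the corresponding spacetime $M'$, with diamond $D'$. We call $g'$ \emph{equivalent} to $g$ if there is a $C^3$ diffeomorphism $\Psi:D\to D'$ such that
\begin{equation}\label{equiv}
\Psi^*g'=c^{4/(n-1)}g,\quad \Box_gc=0\ \text{ in }D,\qquad \Psi=\mathrm{id},\quad c=1\ \text{ near }\ell .
\end{equation}

For coefficients that are independent of time, or analytic in time, such problems are solved by the boundary control method \cite{BK,Eskin}. That method rests on Tataru's unique continuation theorem \cite{Tataru}, which fails for general time dependence \cite{Alinhac}. Kurylev, Lassas, and Uhlmann \cite{KLU} recovered the conformal structure of $D$ from local data for a \emph{nonlinear} wave equation, in which interacting waves create artificial point sources. The obstacles to a linear analogue are discussed in \cite{KLU,KLOU}.

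The known results for linear equations with general time dependence use boundary or scattering data together with geometric hypotheses. Potentials were recovered in Minkowski space \cite{Stefanov} and in product-type geometries \cite{FIKO,ZDJ}. They were also recovered under curvature bounds and near the Minkowski metric \cite{AFO1,AFO2}. For unknown metrics, Oksanen, Rakesh, and Salo proved rigidity of the Minkowski metric \cite{ORS1} and a semiglobal uniqueness theorem \cite{ORS2}; see \cite{CJLT,FO} for further recent work. Oksanen and Sarkkinen \cite{OS} showed that even the full Dirichlet-to-Neumann map need not determine the metric on a whole cylinder. To our knowledge, no earlier theorem recovers a generic time-dependent metric, or its conformal class, from $L_g$.

Our starting point is the method of Li and Li \cite{LL} for random sources in the fractional Helmholtz equation, which builds on \cite{LPS,CHL,LLM}. There, the leading term of a Born series reads off the high-frequency part of a microlocally isotropic Gaussian field, and the later terms are negligible. Quadratic averages of a single realization then converge almost surely to a deterministic limit. Those works use the limit to find the strength of the field in a known geometry. We use the fact that the limit is positive. Every point then scatters waves in every direction, and the random field supplies the interior sources that the nonlinearity supplies in \cite{KLU}.

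We obtain the following results for all $k\ge k_0(n)$.
\begin{itemize}
\item Let $g_0$ be any smooth metric as above, and let $X$ be a microlocally isotropic Gaussian field of regularity $C^k$. Almost surely, every $C^{k-1}$ metric with the same data as $e^{4X/(n-1)}g_0$ is equivalent to it. A random potential on a known smooth spacetime is likewise determined throughout $D$ (Theorem \ref{main}).
\item For a residual set of $g\in\cG^k(\Sigma)$, every $C^k$ metric with the same data is equivalent to $g$. Moreover, $\Psi$ is an isometry on the timelike envelope of $\ell$ (Theorem \ref{generic}).
\end{itemize}
Thus the local linear problem has a positive answer in the almost sure and in the generic sense. Finite smoothness is essential to the method, and we make no claim about an individual $C^\infty$ metric.

Several other ingredients have earlier sources. Smoothing coefficients at a frequency-dependent scale comes from paradifferential calculus \cite{Bony}. Single scattering was described by Fourier integral operators in \cite{Beylkin}, and comparing different scattering angles is the principle of seismic velocity analysis \cite{SdH}. Broken geodesics were used as data in \cite{KLU0}. The labeling of points by their first arrival times is taken from \cite{KLU}.

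Section \ref{s2} fixes notation and proves the law of large numbers. Section \ref{s3} computes the scattering between two rays. Section \ref{s4} recovers the conformal structure and the potential, and proves the two main theorems. Section \ref{s5} lists what remains open, and the appendix proves a propagation estimate.

\section{Preliminaries}\label{s2}

\subsection{Semiclassical notation}

Put $d=n+1$, and let $h>0$ be small. In exponents, $C$ denotes a number that depends only on $n$ and may change from line to line. We write $\Op(b)$ for the semiclassical quantization, with kernel cut off near the diagonal. Let $S$ be the class of $h$-dependent functions whose derivatives of each order $j$ are $O(h^{-j/3})$. The usual calculus holds for symbols in $S$, each order of an expansion gaining $h^{1/3}$ \cite[Chapters 4 and 14]{Zworski}.

We write $u\in H^s(x,\zeta)$ if $u$ is microlocally in $H^s$ at $(x,\zeta)\in T^*M\setminus0$. This implies $\|\Op(b)u\|_{L^2}=o(h^s)$ for $b\in C_0^\infty$ supported near $(x,\zeta)$. Conversely, if $\|\Op(b)u\|_{L^2}=O(h^s)$ for some $b\in S$ elliptic at $(x,\zeta)$, then $u\in H^{s-1}(x,\zeta)$. For real $u$ the sign of $\zeta$ is irrelevant.

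Let $f=(f_h)$ be smooth functions with support in a fixed compact set and with $L^2$ norms polynomially bounded in $1/h$. We say that $f$ is \emph{concentrated} in a compact set $\Gamma\subset T^*M\setminus0$ if $f-\Op(b)f=O(h^\infty)$ in $C^\infty$ whenever $b\in C_0^\infty$ equals $1$ near $\Gamma$. For solutions of wave equations, the term is applied after multiplication by an arbitrary cutoff in time. By nonstationary phase, the integral of a concentrated family is $O(h^\infty)$. For the same reason, concentration is preserved under multiplication by functions whose derivatives of order $j$ are $O(h^{-3j/4})$.

Let $a\in C^r$. Mollifying $a$ in charts at the scale $h^\delta$, with a compactly supported kernel whose moments of orders $1,\dots,r$ vanish, gives smooth $a_\delta$ with
\begin{equation}\label{moll}
\|a-a_\delta\|_{C^j}\lesssim h^{\delta(r-j)}\quad(j\le r),\qquad \|a_\delta\|_{C^j}\lesssim1+h^{\delta(r-j)}\quad(j\ge0).
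\end{equation}
We put $a^\flat=a_{3/4}$ and $a^\sharp=a_{1/3}$. If the leading coefficients of an operator are already smooth near a point under consideration, we leave them unchanged near that point.

\subsection{Microlocally isotropic Gaussian fields}

Fix an auxiliary smooth Riemannian metric on $\R\times\Sigma$.

\begin{assumption}\label{ass}
The field $X$ is a real centered Gaussian field on $\R\times\Sigma$. Its covariance $\mathfrak C$ is a classical pseudodifferential operator with principal symbol $\mu(x)|\xi|^{-m}$, where $\mu>0$ on $M$ and $2k+d<m\le2k+d+2$.
\end{assumption}

An example is $\sqrt\mu\,(1-\Delta)^{-m/4}\dot W$, where $\dot W$ is white noise and $\mu$ is smooth and positive. The next lemma is a phase space form of the single-realization limit in \cite{LL}.

\begin{lemma}\label{lln}
Under Assumption \ref{ass}, almost surely $X\in C^k(\overline M)$ and
\begin{equation}\label{roughX}
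X\notin H^{k+1}(x,\zeta)\quad\text{for every }(x,\zeta)\in T^*M\setminus0 .
\end{equation}
\end{lemma}

\begin{proof}
The derivatives of $X$ of order at most $k$ have covariance operators of order less than $-d$. Their kernels are H\"older continuous, so $X\in C^k$ by Kolmogorov's criterion.

Let $B=\Op(b)$ with $b\in C_0^\infty(T^*M\setminus0)$. The Gaussian quadratic form $\|BX\|_{L^2}^2$ has mean
\[
\operatorname{tr}(B\mathfrak CB^*)=h^{m-d}\Big((2\pi)^{-d}\int|b|^2\mu|\xi|^{-m}\,dx\,d\xi+O(h)\Big).
\]
Its variance is at most $2\|B\mathfrak CB^*\|\operatorname{tr}(B\mathfrak CB^*)=O(h^{2m-d})$. By Chebyshev's inequality and the Borel--Cantelli lemma, along $h=2^{-j}$,
\[
h^{d-m}\|BX\|_{L^2}^2\longrightarrow(2\pi)^{-d}\int|b|^2\mu|\xi|^{-m}\,dx\,d\xi\qquad\text{a.s.}
\]
Apply this to countably many $b\ne0$, chosen so that every nonempty open set contains the support of one of them. All the limits are positive. Since $2(k+1)\ge m-d$, a failure of \eqref{roughX} at any point would make one of them zero.
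\end{proof}

\section{The direct problem}\label{s3}

Fix a smooth positive density $dx$ on $\overline M$, and consider the symmetric operator
\begin{equation}\label{P}
Pu=\operatorname{div}(a\nabla u)+qu,\qquad a^{-1}\in\cG^r(\Sigma),\quad q\in C^r(\overline M;\R).
\end{equation}
Put $p(x,\xi)=\langle\xi,\xi\rangle=a(\xi,\xi)$, and let $H_p$ be its Hamilton field. By a \emph{null covector} we always mean one with $p=0$ and $H_pt>0$. A \emph{bicharacteristic} is an integral curve of $H_p$ through a null covector, and a \emph{ray} is its projection to $M$. As unparametrized curves, both depend only on the conformal class of $a$. Each ray is a graph over $t$.

Let $Gf$ solve $Pu=f$ with zero Cauchy data at $t=-T-2$. The adjoint $G^*$ solves the equation with zero data at $t=T+2$. We have the standard energy estimate
\begin{equation}\label{energy}
\|Gf\|_{H^1(t<\tau)}\lesssim\|f\|_{L^2(t<\tau)}.
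\end{equation}
Let $P^\flat$ and $G^\flat$ be the operators with coefficients $a^\flat,q^\flat$. They satisfy \eqref{energy} uniformly in $h$. The following lemma is proved in the appendix.

\begin{lemma}\label{prop}
Let $r\ge r_0(n)$. Let $f$ be supported in $|t|\le T+1$ and concentrated in a set $\Gamma$ sufficiently close to a bicharacteristic. Then $G^\flat f$ and $G^{\flat*}f$ are concentrated in the union of the integral curves of $H_p$ through $\Gamma$.
\end{lemma}

Let $\rho_1,\rho_2$ be null covectors at points $z_1,z_2$ with $|t(z_j)|<T+1$. Their \emph{half-rays} are the part $\gamma_1$ of the ray of $\rho_1$ in $t\ge t(z_1)$ and the part $\gamma_2$ of the ray of $\rho_2$ in $t\le t(z_2)$. They \emph{cross once} at $x_0$ if $\gamma_1\cap\gamma_2=\{x_0\}$ and $t(z_1)<t(x_0)<t(z_2)$. The covectors $\xi_1,\xi_2$ of the two bicharacteristics at $x_0$ are then not parallel. Hence $\langle\xi_1,\xi_2\rangle<0$, and $\xi_1-\xi_2$ is spacelike. Small perturbations of such half-rays have at most one common point, and it is close to $x_0$.

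We call the pair $(\rho_1,\rho_2)$ \emph{$s$-quiet} if there are compact neighborhoods $\Gamma_j$ of $\rho_j$ such that
\[
(Gf_1,f_2)_{L^2}=O(h^s)
\]
whenever $f_j$ is bounded in $L^2$ and concentrated in $\Gamma_j$. Up to $O(h^\infty)$, we may take $f_j$ supported near $z_j$. Quietness can therefore be decided from sources near $z_1$ and observations near $z_2$.

\begin{theorem}\label{scatter}
There is $C_0=C_0(n)$ such that the following holds for $r\ge r_0(n)$ and $0\le s\le\frac{13}{12}r-C_0$.
\begin{enumerate}
\item[(a)] If $\gamma_1\cap\gamma_2=\emptyset$, then $(\rho_1,\rho_2)$ is $s$-quiet.
\item[(b)] Suppose that the half-rays cross once at $x_0$, and that $P=\Box_{g_0}+q$ near $x_0$ with a smooth metric $g_0$. Put $\zeta=\xi_1-\xi_2$. Then
\[
q\in H^{s+C_0}(x_0,\zeta)\ \Longrightarrow\ (\rho_1,\rho_2)\text{ is $s$-quiet}\ \Longrightarrow\ q\in H^{s-C_0}(x_0,\zeta).
\]
\end{enumerate}
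\end{theorem}

\begin{proof}
\emph{The Born expansion.} Put $u=G^\flat f_1$, $v=G^{\flat*}f_2$, and $R=P-P^\flat$. From $Gf_1=u-GRu$ and $G^*f_2=v-G^*Rv$ we obtain
\begin{equation}\label{born}
(Gf_1,f_2)=(u,f_2)-(Ru,v)+(GRu,Rv).
\end{equation}
The $H^2$ norms of $u$ and $v$ are $O(h^{-C})$. By \eqref{moll} and \eqref{energy}, the last term is $O(h^{3r/2-C})$. By Lemma \ref{prop} and causality, $u$ and $v$ are $O(h^\infty)$ outside thin tubes around $\gamma_1$ and $\gamma_2$. In case (a), the tubes are disjoint if the $\Gamma_j$ are small. Since $R$ is local, the first two terms in \eqref{born} are $O(h^\infty)$, which proves (a).

In case (b), the tubes meet only near $x_0$, where $R=q-q^\flat$. With a cutoff $\kappa$ equal to $1$ near $x_0$, this gives
\begin{equation}\label{single}
(Gf_1,f_2)=-\int\kappa\,(q-q^\flat)\,u\bar v\,dx+O(h^{3r/2-C}).
\end{equation}
The family $\kappa u\bar v$ is $O(h^{-C})$ in $L^2$ and is concentrated near $(x_0,\zeta)$. Thus $q^\flat$ contributes $O(h^\infty)$, and the first implication follows.

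\emph{Choice of sources.} For the second implication, use coordinates with $x_0=(t_0,0)$. Write the null covectors as $(\lambda(x,\eta),\eta)$, and let $\eta_j$ be the spatial part of $\xi_j$. Near $x_0$, solve
\[
\partial_t\varphi=\lambda(x,\partial_y\varphi),\qquad \varphi(t_0,y,\eta)=y\cdot\eta .
\]
For $\theta=(\eta,\sigma)\in\R^d$ near $\theta_0=(\eta_1,1)$, put
\[
\varphi_1=\varphi(x,\eta),\qquad\varphi_2=\sigma\varphi(x,\eta_2),\qquad\Phi(x,\theta)=\varphi_1-\varphi_2 .
\]
At $(x_0,\theta_0)$ we have $\partial_x\Phi=\zeta$. The range of $\partial_\theta\partial_x\Phi$ there is $\xi_1^\perp+\R\xi_2$, so this matrix is invertible.

Solve the transport equations
\[
2\langle d\varphi_j,da_j\rangle+(\Box_{g_0}\varphi_j)a_j=\ii h(\Box_{g_0}+q^\sharp)a_j+O(h^\infty)
\]
by iteration on a short interval $|t-t_0|\le\epsilon$. Take $a_j|_{t=t_0}$ to be a cutoff with small support, equal to $1$ near $y=0$. Each step gains $h\cdot h^{-2/3}$. Hence $a_j\in S$ as a function of $(x,\theta)$, and $a_j$ is bounded away from zero near $(x_0,\theta_0)$. The functions $U_j=e^{\ii\varphi_j/h}a_j$ satisfy $P^\flat U_j=O(h^{r/3})$ on this interval.

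Let $\chi(t)$ rise from $0$ to $1$ inside the interval, and set
\[
u_j=(G^\flat-G^{\flat*})[P^\flat,\chi]U_j .
\]
Then $P^\flat u_j=0$. By Lemma \ref{prop}, $u_j$ is concentrated near the bicharacteristic of $\rho_j$. For $|t-t_0|\le\epsilon$, the energy estimate shows that the forward and backward solutions equal $\chi U_j$ and $(\chi-1)U_j$ up to $O(h^{r/3})$. Hence $u_j=U_j+O(h^{r/3})$ in $H^1$ there.

Let $\chi_1(t)$ rise from $0$ to $1$ near $t(z_1)$, and let $\chi_2(t)$ fall from $1$ to $0$ near $t(z_2)$. Let $f_j$ be $[P^\flat,\chi_j]u_j$, cut off near $z_j$. It is $O(h^{-C})$ in $L^2$, and it is concentrated in $\Gamma_j$ if all supports and the range of $\theta$ are small. For these sources, $u=\chi_1u_1$ and $v=\chi_2u_2$ up to $O(h^\infty)$.

Since $q-q^\flat=O(h^{3r/4})$, replacing $u,v$ by $U_1,U_2$ in \eqref{single} costs $O(h^{3r/4+r/3-C})$. We then drop $q^\flat$ by nonstationary phase. With $A=\kappa a_1\bar a_2$, we get
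\begin{equation}\label{resp}
(Gf_1,f_2)=-\int e^{\ii\Phi(x,\theta)/h}A(x,\theta)q(x)\,dx+O(h^{13r/12-C}).
\end{equation}
This estimate, like the bound in the definition of quietness, is uniform in $\theta$, because $\theta$ may be chosen to depend on $h$.

\emph{Inversion.} Let $\tilde\kappa$ be a cutoff equal to $1$ near $(x_0,\theta_0)$. For any $A\in S$ supported near $x_0$, define
\begin{equation}\label{Q}
Q_Aw(x)=(2\pi h)^{-d}\iint e^{\ii(\Phi(\tilde x,\theta)-\Phi(x,\theta))/h}\,\tilde\kappa(x,\theta)A(\tilde x,\theta)w(\tilde x)\,d\tilde x\,d\theta .
\end{equation}
The change of variables $\xi=-\int_0^1\partial_x\Phi(x+\tau(\tilde x-x),\theta)\,d\tau$ turns the phase into $(x-\tilde x)\cdot\xi$. Thus $Q_A$ is a pseudodifferential operator with symbol in $S$. Modulo $h^{1/3}S$, its symbol at $(x,-\partial_x\Phi(x,\theta))$ is $A(x,\theta)$ times a smooth factor. This factor is independent of $A$ and positive at $(x_0,\theta_0)$.

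For $A=\kappa a_1\bar a_2$, the operator $Q_A$ is therefore elliptic at $(x_0,-\zeta)$. If the pair is $s$-quiet, then \eqref{resp} gives $Q_Aq=O(h^{s-C})$ in $L^2$. This proves the second implication.
\end{proof}

From now on $k\ge k_0(n)$ and $r=k-5$. We choose $k_0$ so that $r\ge r_0$ and $r/12$ exceeds the finitely many dimensional losses below. In particular,
\[
s_j:=r+4+jC_0\le\tfrac{13}{12}r-C_0,\qquad j=0,1,2,3 .
\]
Given a smooth metric $g_0$, we call $q\in C^r(\overline M;\R)$ \emph{rough} if $q\notin H^{s_0}(x,\zeta)$ for every $x\in M$ and every spacelike $\zeta$.

\section{The inverse problem}\label{s4}

Suppose that $g\in\cG^k(\Sigma)$ and $g'\in\cG^{k-1}(\Sigma')$ satisfy $L_g=L_{g'}$. Primes refer to $g'$. For $\phi\in C_0^\infty(U)$ we have $L_g\Box_g\phi=\phi$, and hence $\Box_{g'}\phi=\Box_{g'}L_{g'}\Box_g\phi=\Box_g\phi$. Thus $g=g'$ on $U$.

\subsection{Arrival times}\label{arr}

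Choose $\tau_1\in(0,\frac12)$ and a ball $\omega_2\Subset\omega$ about $y_0$ with two properties, in both time directions.
\begin{itemize}
\item Causal curves from $N=[-T,T]\times\omega_2$ stay in $U$ for time $\tau_1$.
\item From each point of $N$, each line $\R\times\{y\}$ with $y\in\omega_2$ is reached by a timelike curve in time less than $\tau_1$.
\end{itemize}
Choose balls $\omega_0\Subset\omega_1\Subset\omega_2$ about $y_0$, and put $V=(-T-1,T+1)\times\omega_1$. These choices depend only on $g|_U$.

Write $\le$ and $\ll$ for the causal and chronological relations. Let $K$ be the compact set of all $x$ with $(-T,y_0)\le x\le(T,y_0)$. For $x\in K\cup N$ and $y\in\overline\omega_0$, define
\[
t^+(x,y)=\min\{t:x\le(t,y)\},\qquad t^-(x,y)=\max\{t:(t,y)\le x\}.
\]
These numbers lie in $(-T-\tau_1,T+\tau_1)$. They are continuous in $(x,y)$, because $\le$ is closed, $\ll$ is open, and $\partial_t$ is timelike in $U$. Put
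\[
F(x)=\big(t^+(x,\cdot),t^-(x,\cdot)\big)\in C(\overline\omega_0)^2 .
\]
Then $F=F'$ on $N$, and
\begin{equation}\label{inD}
x\in D\iff t^+(x,y_0)<T\ \text{ and }\ t^-(x,y_0)>-T .
\end{equation}

We call $(t^+(x,y),y)$ a \emph{first arrival point} of $x$, and $(t^-(x,y),y)$ a \emph{last departure point}. Neither is chronologically related to $x$. A causal path whose endpoints are not chronologically related is an unbroken ray \cite[Proposition 10.46]{ONeill}. This gives the following shortcut principle.

\smallskip
\noindent(S)\quad\emph{Every causal path from $x$ to a first arrival point, or from a last departure point to $x$, lies on a single ray.}

\begin{lemma}\label{inj}
\textup{(a)} Let $F(x)=F'(x')$. Suppose that a ray joins $x$ to a first arrival or last departure point $z\ne x$ over the open ball $\omega_0$. Then the $g'$-ray with the same tangent at $z$ passes through $x'$, and $x'\neq z$.

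\textup{(b)} The map $F$ is injective on $K\cup N$.
\end{lemma}

\begin{proof}
(a) Say that $z$ is a first arrival point. Take $\tilde z$ on the ray slightly before $z$, still over $\omega_0$. It is a first arrival point of $x$, since otherwise $x\ll\tilde z\le z$. Both $\tilde z$ and $z$ are then first arrival points of $x'$. Apply (S) to a path $x'\le\tilde z\le z$.

(b) Suppose that $F(x)=F(\tilde x)$, $x\neq\tilde x$, and $t(x)\le t(\tilde x)$. A ray projects to a set of measure zero in $\omega_0$. Hence two different rays join $x$ to first arrival points over $\omega_0$. By (a) with $g'=g$, both pass through $\tilde x$ before they arrive. Switching from one to the other at $\tilde x$ contradicts (S).
\end{proof}

For $x\in D$ not over $\overline\omega_1$, let $E^+(x)$ be the set of null covectors at first arrival points of $x$ whose rays pass through $x$. We normalize them to have unit length in the coordinates of $U$. Define $E^-(x)$ in the same way with last departure points. Each of these sets has an element over every $y\in\overline\omega_0$. By continuity of $t^\pm$, if $x_j\to x$, then every sequence $\rho^j\in E^\pm(x_j)$ has a subsequence converging to an element of $E^\pm(x)$.

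Fix $\tau_0>0$ such that rays from $[-T-\tau_1,T+\tau_1]\times\overline\omega_0$ stay in $V$ for time $2\tau_0$. Whenever we speak of the half-rays or the quietness of a pair $(\rho_1,\rho_2)\in E^-\times E^+$, we first move $\rho_1$ forward and $\rho_2$ backward by the time $\tau_0$. This operation is the same for $g$ and $g'$. With this convention, (S) implies the following.

\smallskip
\noindent(C)\quad\emph{If $\rho_1\in E^-(x)$ and $\rho_2\in E^+(x)$ lie on different rays, then their half-rays cross once, at $x$.}

\smallskip
\noindent Indeed, switching rays at a second common point would produce a broken path forbidden by (S).

\subsection{Recovery of the conformal structure}

In this subsection $g=w^{4/(n-1)}g_0$, where $g_0$ is smooth, $w=e^X$, and $X\in C^k(\overline M)$ satisfies \eqref{roughX}.

To a metric $\hat g$, a positive function $\hat w$, and a smooth density $dx$, we associate the operator
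\begin{equation}\label{norm}
\frac{dV_{\hat g}}{dx}\;\hat w^{-1}\,\Box_{\hat g}\,\hat w^{-1},
\end{equation}
which has the form \eqref{P}. By \eqref{conf}, the choice $(g,w,dV_{g_0})$ gives
\[
P=\Box_{g_0}+q,\qquad q=-\Box_{g_0}X-\langle dX,dX\rangle_{g_0}.
\]
This potential is rough. Indeed, $s_0=k-1$, the quadratic term is $C^{k-1}$, and $\Box_{g_0}$ is elliptic at spacelike covectors. So $q\in H^{s_0}(x,\zeta)$ would give $X\in H^{k+1}(x,\zeta)$.

Define $P'$ by \eqref{norm} from $g'$, using a function and a density that equal $w$ and $dV_{g_0}$ on $V$. Then $G$ and $G'$ agree for sources and observations in $V$. Hence $P$ and $P'$ have the same $s$-quiet pairs over $V$.

\begin{lemma}\label{local}
Let $x_0\in D\setminus N$ and $x_0'\in D'\setminus N$ satisfy $F(x_0)=F'(x_0')$. Then there is a conformal $C^{k-2}$ diffeomorphism $\psi$ between neighborhoods of $x_0$ and $x_0'$ such that $\psi(x_0)=x_0'$ and $F'\circ\psi=F$.
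\end{lemma}

\begin{proof}
Call an element of $E^\pm(x_0)\cap E'^{\pm}(x_0')$ \emph{shared}. By Lemma \ref{inj}(a), there are shared elements of both signs over every $y\in\omega_0$. We can therefore choose a shared element of either sign that avoids finitely many prescribed rays of $g$ and $g'$.

\emph{Step 1: construction of $\psi$.} Take shared $\rho_1\in E^-$ and $\rho_2\in E^+$ that lie on different rays in both spacetimes. By (C), their half-rays cross once in each, at $x_0$ and at $x_0'$. Let $\xi_1,\xi_2$ be their covectors at $x_0$.

Let $x$ be near $x_0$, and let $\eta_j$ be null covectors at $x$ near $\xi_j$. Follow their bicharacteristics to the two time levels at which the original half-rays end. This gives covectors $\rho_j(x,\eta_j)$ over $V$ whose half-rays cross once, at $x$. Since $q$ is rough, Theorem \ref{scatter}(b) shows that this pair is not $s_1$-quiet. By Theorem \ref{scatter}(a) for $P'$, its $g'$-half-rays meet.

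The common point $Y(x,\eta_1,\eta_2)$ is unique and close to $x_0'$. It is a $C^{k-2}$ function by the implicit function theorem. Indeed, the two rays have different velocities, so the time of meeting solves a nondegenerate scalar equation. Let $\eta_j'$ be the covectors of the two $g'$-bicharacteristics at $Y$.

On $\{p=0\}$, the form $\xi\cdot dx$ annihilates $H_p$ and is invariant under its flow. The same holds for $g'$. Pulling this form back by $\rho_j(x,\eta_j)$, in either spacetime, gives the identity of one-forms
\begin{equation}\label{contact}
\eta_j'\cdot dY=\eta_j\cdot dx,\qquad j=1,2 .
\end{equation}
If only $\eta_2$ varies, then $Y$ moves along the first $g'$-ray. Since $\langle\eta_1',\eta_2'\rangle\ne0$, the identity with $j=2$ shows that $Y$ does not move at all. The same applies to $\eta_1$. Thus $Y=\psi(x)$, and $\eta_j=d\psi^T\eta_j'$.

The covectors $\eta_1$ fill an open part of the null cone and hence span $T_x^*M$. So $d\psi$ is invertible. Since $d\ge3$, an open part of the null cone determines a Lorentzian form up to a positive factor. Hence $\psi$ is conformal, and it preserves the time orientation. For $\rho=\rho_j$ and $\xi=\xi_j$, we have proved the following property.

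\smallskip
\noindent$(*)$\quad\emph{For null $(x,\eta)$ near $(x_0,\xi)$, the $g$-bicharacteristic through $(x,\eta)$ and the $g'$-bicharacteristic through $(\psi(x),(d\psi^T)^{-1}\eta)$ coincide near $\rho$.}

\smallskip
Property $(*)$ for a single $\rho$ determines the germ of $\psi$. Indeed, two nonparallel choices of $\eta$ give two $g'$-rays whose only common point near $x_0'$ is $\psi(x)$. Any two shared elements of one sign can be paired with the same shared element of the other sign. Consequently, one germ $\psi$ satisfies $(*)$ for all shared elements.

\emph{Step 2: every element of $E^\pm(x_0)$ is shared.} By time reversal, it suffices to treat $\rho_2\in E^+(x_0)$. Its base point $z_2$ is also a first arrival point of $x_0'$. Choose shared $\rho_1,\tilde\rho_1\in E^-$ on different $g'$-rays, neither lying on the $g$-ray of $\rho_2$. By (C) and Theorem \ref{scatter}, the $g'$-half-ray of $\rho_2$ meets those of $\rho_1$ and $\tilde\rho_1$. Call the meeting points $x_1$ and $\tilde x_1$, labeled so that $t(x_1)\le t(\tilde x_1)$.

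Suppose that $t(\tilde x_1)<t(x_0')$. Consider the causal path from the base point of $\rho_1$ through $x_1$ and $\tilde x_1$ to $x_0'$. Its first and last legs lie on different rays, which contradicts (S). Hence $t(\tilde x_1)\ge t(x_0')$. Now (S), applied to the path from $x_0'$ through $\tilde x_1$ to $z_2$, shows that $\rho_2\in E'^+(x_0')$.

\emph{Step 3: every element of $E'^{\pm}(x_0')$ is shared.} This step needs more care, because $g'$ is not assumed to be rough. Let $\rho_2\in E'^+(x_0')$, and let $\rho_1\in E^-$ be shared and on a different $g'$-ray. We show that their $g$-half-rays meet. The argument of Step 2, with the two spacetimes exchanged, then applies.

First change $g'$ by a $C^{k-2}$ diffeomorphism that is supported near $x_0'$, is $C^1$-close to the identity, and replaces $\psi$ near $x_0$ by its affine approximation in charts. This makes $\psi$ smooth near $x_0$ and does not affect the data on $V$. Identify neighborhoods of $x_0$ and $x_0'$ by $\psi$. There $g'=\tilde w^{4/(n-1)}g_0$ with $\tilde w\in C^{k-3}$. Using $\tilde w$ and $dV_{g_0}$ in \eqref{norm} near $x_0'$, we get $P'=\Box_{g_0}+q'$ near that point. All coefficients of $P'$ are $C^r$.

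Choose a shared $\rho_3\in E^+$ that forms a pair with $\rho_1$ as in Step 1. Let $\xi_1,\xi_2,\xi_3$ be the covectors at $x_0'$ of the $g'$-bicharacteristics of $\rho_1,\rho_2,\rho_3$. For small $\epsilon>0$, put
\[
\zeta=\xi_1-\epsilon\xi_2,\qquad\sigma=\frac{\epsilon\langle\xi_1,\xi_2\rangle}{\langle\zeta,\xi_3\rangle}>0,\qquad\eta=\zeta+\sigma\xi_3 .
\]
Then $\eta$ is null and close to $\xi_1$, and $\eta-\sigma\xi_3=\zeta$. By $(*)$ and homogeneity, $(\eta,\sigma\xi_3)$ corresponds to the same pair over $V$ in both spacetimes. Its half-rays cross once in each.

We now apply Theorem \ref{scatter}(b) three times. Since $q$ is rough, this pair is not $s_1$-quiet. Hence $q'\notin H^{s_2}(x_0',\zeta)$. Hence $(\rho_1,\epsilon\rho_2)$, whose $g'$-half-rays cross once by (C), is not $s_3$-quiet. By Theorem \ref{scatter}(a) for $P$, its $g$-half-rays meet, as claimed.

\emph{Step 4: equality of arrival times.} We now know that $E^\pm(x_0)=E'^{\pm}(x_0')$. These sets are compact, and $(*)$ holds at each of their elements. For $x$ near $x_0$, each element of $E^+(x)$ is close to one of them. By $(*)$, its $g'$-ray passes through $\psi(x)$. Thus $t'^+(\psi(x),\cdot)\le t^+(x,\cdot)$.

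Likewise, each element of $E'^+(\psi(x))$ is close to a shared element, so by $(*)$ its $g$-ray passes through $x$. This gives the reverse inequality. The argument for $t^-$ is the same.
\end{proof}

\begin{theorem}\label{confthm}
There is a conformal $C^{k-2}$ diffeomorphism $\Psi:D\to D'$ that is the identity on $D\cap N$.
\end{theorem}

\begin{proof}
Let $W$ be the set of $x\in D$ with $F(x)\in F'(D')$. It contains $D\cap N$. It is closed in $D$, by compactness of $K'$ and \eqref{inD}.

Suppose that $F(x)=F'(x')$ with $x\in D$ and $x'\in D'$. If one of the points is in $N$, then $x=x'$ by Lemma \ref{inj}(b), and $F=F'$ nearby. Otherwise Lemma \ref{local} applies. Thus $W$ is open. Since $D$ is connected, $W=D$.

The same argument in $D'$ gives $F(D)=F'(D')$. Hence $\Psi=F'^{-1}\circ F$ is a bijection. Locally it is either the identity or a map from Lemma \ref{local}.
\end{proof}

\subsection{Recovery of the potential}

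One spacelike covector is the difference of many pairs of null covectors. The same fluctuation of $q$ is therefore seen along many broken rays. Comparing these views at the next order in $h$ determines the potential pointwise.

\begin{theorem}\label{pot}
Let $g_0$ be smooth, let $q,q'\in C^r(\overline M;\R)$, and let $q$ be rough. Put $P=\Box_{g_0}+q$ and $P'=\Box_{g_0}+q'$. Let two half-rays with endpoints $z_1,z_2$ cross once at $x_0$. Suppose that $q=q'$ near $z_1$ and $z_2$, and that $(Gf_1,f_2)=(G'f_1,f_2)$ for all $f_j$ supported near $z_j$. Then $q(x_0)=q'(x_0)$.
\end{theorem}

\begin{proof}
Let $I_1(x,\xi)$ be the integral of $q'-q$ along the flow of $H_p$, from the level $t=t(z_1)$ to $(x,\xi)$. Let $I_2(x,\xi)$ be the integral from $(x,\xi)$ to the level $t=t(z_2)$. Both are $C^1$ and homogeneous of degree $-1$ in $\xi$.

\emph{Comparison of the waves.} We seek $B=1+h\Op(b)$, with $b\in S$, such that
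\[
(\Box_{g_0}+q'^{\sharp})B=B(\Box_{g_0}+q^\sharp)+O(h^\infty)
\]
microlocally near the first bicharacteristic, from slightly before $z_1$ up to $t=T+1$. This is the equation
\[
h[\Box_{g_0},\Op(b)]+q'^{\sharp}-q^\sharp+h\big(q'^{\sharp}\Op(b)-\Op(b)q^\sharp\big)=O(h^\infty).
\]
Modulo $h^{1/3}S$, it reads $\ii H_pb+q'^{\sharp}-q^\sharp=0$. Successive integration along the smooth flow of $H_p$ and asymptotic summation give a solution. It vanishes near $z_1$ and satisfies $b=\ii I_1+o(1)$ uniformly.

Take the sources $f_1,f_2$ that give \eqref{resp} for $P$, with sufficiently small supports. Then $Bf_1=f_1+O(h^\infty)$, and so
\[
P'^{\flat}BG^\flat f_1=f_1+O(h^{r/3-C}).
\]
By \eqref{energy}, $G'^{\flat}f_1=BG^\flat f_1+O(h^{r/3-C})$. Near $x_0$, stationary phase gives
\[
BU_1=e^{\ii\varphi_1/h}(a_1+h\tilde a_1),\qquad\tilde a_1\in S,\quad\tilde a_1=\ii I_1(x,d\varphi_1)a_1+o(1).
\]
The backward construction from $z_2$ gives the same formula for $U_2$, with $-\ii I_2$ in place of $\ii I_1$.

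Insert these expressions into \eqref{single} for $P'$. We obtain \eqref{resp} for $G'$ and $q'$, with the same sources and phase, and with the amplitude
\[
A'=A+hA_1,\qquad A_1\in S,\quad A_1=\ii\big(I_1(x,d\varphi_1)+I_2(x,d\varphi_2)\big)A+o(1).
\]
Equality of the data gives $Q_{A'}q'=Q_Aq+O(h^{13r/12-C})$ for the operators \eqref{Q}. Equivalently,
\[
Q_{A'}(q'-q)=-hQ_{A_1}q+O(h^{13r/12-C}).
\]
Apply a parametrix of $Q_{A'}$. For every cutoff $\chi$ supported sufficiently near $(x_0,\xi_2-\xi_1)$,
\begin{equation}\label{diff}
\Op(\chi)(q'-q)=-h\Op(\chi)\Op(e)q+O(h^{13r/12-C})\quad\text{in }L^2 .
\end{equation}
Here $e\in S$ converges uniformly near that point to a continuous function. Its value at the point is $\ii(I_1(x_0,\xi_1)+I_2(x_0,\xi_2))$.

\emph{Comparison of scattering angles.} The hypotheses persist if $x_0$ is replaced by a nearby point $x$, and $\xi_j$ by any null covector $\eta_j$ at $x$ in a small conic neighborhood of $\xi_j$. Take two such pairs at $x$ with the same difference $\zeta=\eta_1-\eta_2$. The left side of \eqref{diff} is the same for both. Subtraction gives
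\[
\Op(\chi)\Op(e-\tilde e)q=O(h^{13r/12-C}).
\]
If the two values of $I_1+I_2$ were different, then $e-\tilde e$ would be elliptic at $(x,-\zeta)$. This would give $q\in H^{s_0}(x,\zeta)$, contrary to roughness. Hence $I_1(x,\eta_1)+I_2(x,\eta_2)$ depends only on $x$ and $\eta_1-\eta_2$.

Fix $x$. The map $(\eta_1,\eta_2)\mapsto\eta_1-\eta_2$ is a submersion on pairs of nonparallel null covectors. The vectors tangent to its fibers are the pairs $(\nu,\nu)$ with $\nu\in\eta_1^\perp\cap\eta_2^\perp$. Therefore
\[
\partial_\xi I_1(x,\eta_1)\nu+\partial_\xi I_2(x,\eta_2)\nu=0,\qquad\nu\in\eta_1^\perp\cap\eta_2^\perp .
\]
Replacing $\eta_1$ by $2\eta_1$ divides the first term by $4$ and leaves the second unchanged. So both terms vanish.

Three pairwise nonparallel null covectors are linearly independent. Thus, as $\eta_2$ varies, the spaces $\eta_1^\perp\cap\eta_2^\perp$ span $\eta_1^\perp$, which is the tangent space of the cone. It follows that $I_1(x,\cdot)$ is locally constant on the cone. Being homogeneous of degree $-1$, it is zero. This holds at all null covectors near $(x_0,\xi_1)$, so $(q'-q)(x_0)=H_pI_1(x_0,\xi_1)=0$.
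\end{proof}

\subsection{Uniqueness}

We can now prove the main results.

\begin{theorem}\label{main}
Let $n\ge2$, $k\ge k_0(n)$, and let $X$ satisfy Assumption \ref{ass}. Almost surely, the following statements hold for every smooth $g_0\in\cG^k(\Sigma)$.
\begin{enumerate}
\item[(a)] Let $g=e^{4X/(n-1)}g_0$. For every $\Sigma'$, every $g'\in\cG^{k-1}(\Sigma')$ with $L_{g'}=L_g$ is equivalent to $g$ in the sense of \eqref{equiv}.
\item[(b)] Let $q=q_0+X$ with $q_0$ real and smooth, and let $q'\in C^k(\overline M;\R)$. If $\Box_{g_0}+q$ and $\Box_{g_0}+q'$ have the same source-to-solution map on $U$, then $q=q'$ in $D$.
\end{enumerate}
In fact, both statements hold for every $X\in C^k(\overline M;\R)$ satisfying \eqref{roughX}.
\end{theorem}

\begin{proof}
By Lemma \ref{lln}, it suffices to prove the last assertion.

(a) Take $\Psi$ from Theorem \ref{confthm}, and write $\Psi^*g'=w'^{4/(n-1)}g_0$ on $D$. Then $q'=-\Box_{g_0}w'/w'$ belongs to $C^r(D)$. On $D\cap N$ we have $w'=w$ and $q'=q$.

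Let $x_0\in D\setminus N$. By \eqref{inD}, its first arrival and last departure points over all $y$ near $y_0$ lie in $D$. Choose $\rho_1\in E^-(x_0)$ and $\rho_2\in E^+(x_0)$ at such points and on different rays. By (C), their half-rays cross once. Since $D$ is causally convex, the endpoints $z_j$ have compact neighborhoods $O_j\subset D\cap V$.

The set of points on causal curves from $O_1$ to $O_2$ is a compact subset of $D$. The map $\Psi$ carries it to the corresponding subset of $D'$. By finite speed of propagation, the response in $O_2$ to sources in $O_1$ depends only on the coefficients near this set.

Extend $q'$ from a neighborhood of this set and of $O_1\cup O_2$ to a function in $C^r(\overline M)$. By \eqref{conf} and $L_g=L_{g'}$, the operators $\Box_{g_0}+q$ and $\Box_{g_0}+q'$ then satisfy the hypotheses of Theorem \ref{pot}. Hence $q(x_0)=q'(x_0)$.

Thus $(\Box_{g_0}+q)w'=0$ throughout $D$. By \eqref{conf}, $c=w'/w$ satisfies $\Box_gc=0$, which proves \eqref{equiv}.

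(b) Testing the data on $(\Box_{g_0}+q)\phi$, with $\phi\in C_0^\infty(U)$, gives $q=q'$ on $U$. By \eqref{roughX}, $q$ is rough if we take $r=k$. At points of $D\setminus N$, apply (C) for $g_0$ and Theorem \ref{pot} with this value of $r$.
\end{proof}

To pass from random to generic metrics, we need a compactness statement.

\begin{lemma}\label{closed}
Let $(g_j,g_j')\to(g,g')$ in $\cG^k(\Sigma)\times\cG^{k-1}(\Sigma')$. Suppose that $g_j'$ is equivalent to $g_j$ for each $j$, and that $g=g'$ on $U$. Then $g'$ is equivalent to $g$.
\end{lemma}

\begin{proof}
Write $\Psi_j^*g_j'=\Omega_j^2g_j$ and $\Upsilon_j=d\log\Omega_j$. We use two standard facts of conformal geometry in dimension $d\ge3$ \cite{BEG}.

First, the transformation laws of the Christoffel symbols and of the Schouten tensor express the first derivatives of $(\Psi,d\Psi,\Omega,\Upsilon)$ in terms of these same quantities. Hence their values at one point determine a conformal map on a connected set. Also, bounds on them and on $\Omega^{-1}$ give bounds on higher derivatives.

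Second, a conformal map preserves the tractor connection. A metric identifies the tractor bundle with $\R\oplus T^*M\oplus\R$, and the connection coefficients then involve at most two derivatives of the metric. In the splittings given by $g_j'$ and $g_j$, pullback by $\Psi_j$ is a triangular matrix $\mathcal T_j$. Among its entries are $\Omega_j^{-1}$, $\Omega_j$, $\Omega_j^{-1}d\Psi_j^T$, and $-\Omega_j^{-1}\Upsilon_j$.

On $\ell$ we have $\mathcal T_j=\mathrm{id}$. Every point of the diamond $D_j$ of $g_j$ is joined to $\ell$ by a timelike curve in $D_j$. This curve and its image are timelike, so their Riemannian lengths are uniformly bounded. Parallel transport along both is therefore uniformly bounded, and so is $\mathcal T_j$. By the first fact, $\Psi_j$ is bounded in $C^4$ and $\log\Omega_j$ is bounded in $C^3$.

Each compact subset of $D$ lies in $D_j$ for large $j$. A subsequence thus converges locally on $D$ to a conformal map $\Psi$, whose factor $c$ satisfies $\Box_gc=0$. By the first fact and $g|_U=g'|_U$, the map $\Psi$ is the identity near $\ell$. Every point of $D$ lies on a timelike curve in $D$ with both ends on $\ell$, so $\Psi(D)\subset D'$.

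The same argument applies to $\Psi_j^{-1}$. The compositions of the two limits are conformal and equal the identity near $\ell$, hence everywhere.
\end{proof}

Consider smooth families of curves $t\mapsto(t,y(s,t))$, where $s\in[0,1]$ and $t\in[a,b]\subset(-T,T)$, such that
\begin{equation}\label{family}
y(0,\cdot)=y(\cdot,a)=y(\cdot,b)=y_0 .
\end{equation}
The \emph{timelike envelope} $D_*\subset D$ of $\ell$ is the union of all such families that consist of timelike curves; compare \cite{Strohmaier}. For a product metric $-dt^2+g_\Sigma$ we have $D_*=D$, as one sees by traveling out and back along the same spatial path.

\begin{theorem}\label{generic}
Let $n\ge2$ and $k\ge k_0(n)$. There is a residual set $\mathcal R\subset\cG^k(\Sigma)$ with the following property. If $g\in\mathcal R$, $\Sigma'$ is arbitrary, $g'\in\cG^k(\Sigma')$, and $L_{g'}=L_g$, then \eqref{equiv} holds. Moreover, $c=1$ on $D_*$, so that $\Psi^*g'=g$ there.
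\end{theorem}

\begin{proof}
Up to diffeomorphism, there are countably many choices of $\Sigma'\supset\omega$. By the Arzel\`a--Ascoli theorem, $\cG^k(\Sigma')$ is covered by countably many compact sets $\mathcal K\subset\cG^{k-1}(\Sigma')$. Fix one such $\Sigma'$ and $\mathcal K$.

The set $Z$ of pairs $(g,g')\in\cG^k(\Sigma)\times\mathcal K$ with $L_g=L_{g'}$ is closed. Indeed, by the energy estimate and uniqueness, solutions of \eqref{wave} converge weakly in $H^1$ when the metrics converge. By Lemma \ref{closed}, the equivalent pairs form a closed subset of $Z$. The inequivalent pairs in $Z$ thus form a countable union of closed sets. Since $\mathcal K$ is compact, their projection $\mathcal B\subset\cG^k(\Sigma)$ is also such a union.

Fix a realization $X\in C^k$ satisfying \eqref{roughX}. By Theorem \ref{main}, $\mathcal B$ contains none of the metrics $e^{4\epsilon X/(n-1)}g_0$ with $g_0$ smooth and $\epsilon>0$. These metrics are dense, so $\mathcal B$ is meager. This proves the first assertion.

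For the second, fix a countable $C^1$-dense set of families \eqref{family}. Let $H$ be one of them, and let $j\ge1$ be an integer. Consider the open set of metrics for which $H$ is timelike. Let $\mathcal B_{H,j}$ be its subset for which $\Box_gu=0$ has a weak solution on the $1/j$-neighborhood of the image of $H$ such that:
\begin{itemize}
\item $\|u\|_{W^{1,\infty}}\le j$;
\item $u=0$ on the $1/j$-neighborhood of $[a,b]\times\{y_0\}$;
\item $|u|\ge1/j$ somewhere on the image of $H$.
\end{itemize}
This subset is relatively closed, by the Arzel\`a--Ascoli theorem and weak compactness.

Give $\Sigma$ a compatible real analytic structure. We claim that $\mathcal B_{H,j}$ contains no analytic metric. For small $\epsilon$, consider the tubes
\[
\{(t,y):a\le t\le b,\ \operatorname{dist}(y,y(s,t))\le\epsilon\},\qquad 0\le s\le1 .
\]
Their lateral boundaries are timelike, hence noncharacteristic. The first tube, and the ends of all the tubes, lie in the open set where $u=0$. A first contact of a tube with $\supp u$ would contradict Holmgren's theorem \cite[Theorem 8.6.5]{Hormander}. Thus $u=0$ on the image of $H$, which proves the claim.

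Analytic metrics are dense, so each $\mathcal B_{H,j}$ is nowhere dense. Remove these sets as well. For the remaining metrics, the solution $u=c-1$ vanishes on the images of all timelike families in our countable set. By continuity, it vanishes on $D_*$.
\end{proof}

\section{Conclusion}\label{s5}

We have shown that linear measurements near one world line determine the causal diamond up to the gauge \eqref{equiv}. This holds almost surely for a random conformal factor, and generically in $C^k$. The single-realization limit guarantees that every point scatters. The leading Born term then reveals which rays meet, and its first correction reveals the potential.

The argument does not treat generic $C^\infty$ metrics, and we have not tried to find the least admissible $k_0$. We also do not know whether $c=1$ holds generically on $D\setminus D_*$, or almost surely in Theorem \ref{main}. Both would follow from unique continuation for the single equation $\Box_gc=0$.

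\appendix
\section{Propagation for the regularized operator}

We prove Lemma \ref{prop} for $u=G^\flat f$; the backward case is the same. We work in a chart around the ray. Near the bicharacteristic we have $H_pt>0$ and $\xi\ne0$. Let $\hat\Gamma$ be the union of the integral curves through $\Gamma$.

Transporting cutoffs from the section $\{t=0\}$ gives $C^{r-1}$ functions $b_1,b_2$ with $H_pb_j=0$. We choose them so that $b_1=1$ near $\hat\Gamma$ and $b_2=1$ near $\supp b_1$. Mollify them at the scale $h^{1/8}$, cut them off very close to $t=\pm(T+2)$, and put $B_j=\Op(b_j)$. The cutoffs in time play no role, because $u=0$ for $t<-T-1$ and \eqref{energy} involves only earlier times. We claim that, for $\tau<\tau'$ below the final cutoff,
\begin{equation}\label{gain}
\|(1-B_2)u\|_{H^1(t<\tau)}\lesssim h\|(1-B_1)u\|_{H^1(t<\tau')}+O(h^\infty).
\end{equation}

All symbols involved lose at most $h^{-3/4}$ per derivative in $x$ and $h^{-1/8}$ per derivative in $\xi$. The substitution $x=h^{5/16}\tilde x$, $\xi=h^{-5/16}\tilde\xi$ is implemented by a unitary dilation, and it takes this class to the standard class $S_{7/16}$. By \cite[Chapter 4]{Zworski}, the operators in this class are bounded on $L^2$, and each order of a composition expansion gains $h^{1/8}$. Symbols with separated supports compose to $O(h^\infty)$.

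Expand the symbol of $[h^2P^\flat,B_2]$ through order $16$. The remainder is $O(h^2)$ in the class above. The explicit terms are $\ii h\{p^\flat,b_2\}$ and terms with a factor $h^j$, $j\ge2$, which contain boundedly many derivatives of the coefficients and of $b_2$.

The Calder\'on--Vaillancourt theorem requires only $N_0=N_0(n)$ derivatives of a symbol. For $r\ge r_0(n)$, \eqref{moll} shows that the terms with $j\ge2$ are $O(h^2)$ in $C^{N_0}$. It also shows that $\{p^\flat,b_2\}=O(h)$ in $C^{N_0}$, since this bracket vanished before mollification. Thus $[P^\flat,B_2]=O(1)$ on $L^2$, away from the cutoffs in time.

The symbol of this commutator is $O(h^\infty)$ outside $\supp db_2$, and on that set $b_1=0$ and $\xi\ne0$. Let $\Pi$ quantize a fixed smooth cutoff that equals $1$ near $\supp db_2\cap\{-T-1\le t\le\tau\}$. Choose its support in $\{t<\tau'\}$, away from $\supp b_1$ and from the zero section. For $t<\tau$, we then have
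\[
P^\flat(1-B_2)u=(1-B_2)f-[P^\flat,B_2]u=-[P^\flat,B_2]\,\Pi(1-B_1)u+O(h^\infty).
\]
Since $\|\Pi v\|_{L^2}\lesssim h\|v\|_{H^1(t<\tau')}$, the energy estimate gives \eqref{gain}.

Iterate \eqref{gain} with any number of nested cutoffs. This yields $(1-B_2)u=O(h^\infty)$ in $H^1(t<\tau)$. The higher-order energy estimates bound each Sobolev norm of $u$ by a power of $1/h$, so interpolation gives the same decay in $C^\infty$. The support of $b_2$ can be taken arbitrarily close to $\hat\Gamma$, and the lemma follows. \qed

\begin{thebibliography}{99}

\bibitem{AFO1} S. Alexakis, A. Feizmohammadi, and L. Oksanen, Lorentzian Calder\'on problem under curvature bounds, Invent. Math. 229 (2022).

\bibitem{AFO2} S. Alexakis, A. Feizmohammadi, and L. Oksanen, Lorentzian Calder\'on problem near the Minkowski geometry, J. Eur. Math. Soc. 27 (2025).

\bibitem{Alinhac} S. Alinhac, Non-unicit\'e du probl\`eme de Cauchy, Ann. of Math. 117 (1983).

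\bibitem{BEG} T. N. Bailey, M. G. Eastwood, and A. R. Gover, Thomas's structure bundle for conformal, projective and related structures, Rocky Mountain J. Math. 24 (1994).

\bibitem{BK} M. Belishev and Y. Kurylev, To the reconstruction of a Riemannian manifold via its spectral data (BC-method), Comm. Partial Differential Equations 17 (1992).

\bibitem{Beylkin} G. Beylkin, Imaging of discontinuities in the inverse scattering problem by inversion of a causal generalized Radon transform, J. Math. Phys. 26 (1985).

\bibitem{Bony} J.-M. Bony, Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires, Ann. Sci. \'Ec. Norm. Sup\'er. 14 (1981).

\bibitem{CHL} P. Caro, T. Helin, and M. Lassas, Inverse scattering for a random potential, Anal. Appl. 17 (2019).

\bibitem{CJLT} L. Chen, Y. Jiang, H. Liu, and L. Tao, Global recovery of Lorentzian principal geometry from the hyperbolic Dirichlet-to-Neumann map, arXiv:2608.29332.

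\bibitem{Eskin} G. Eskin, Inverse hyperbolic problems with time-dependent coefficients, Comm. Partial Differential Equations 32 (2007).

\bibitem{FIKO} A. Feizmohammadi, J. Ilmavirta, Y. Kian, and L. Oksanen, Recovery of time-dependent coefficients from boundary data for hyperbolic equations, J. Spectr. Theory 11 (2021).

\bibitem{FO} S. Filippas and L. Oksanen, Stability for a formally determined Lorentzian inverse problem, arXiv:2610.10413.

\bibitem{Hormander} L. H\"ormander, The Analysis of Linear Partial Differential Operators I, Springer, 1983.

\bibitem{KLOU} Y. Kurylev, M. Lassas, L. Oksanen, and G. Uhlmann, Inverse problem for Einstein-scalar field equations, Duke Math. J. 171 (2022).

\bibitem{KLU0} Y. Kurylev, M. Lassas, and G. Uhlmann, Rigidity of broken geodesic flow and inverse problems, Amer. J. Math. 132 (2010).

\bibitem{KLU} Y. Kurylev, M. Lassas, and G. Uhlmann, Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations, Invent. Math. 212 (2018).

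\bibitem{LPS} M. Lassas, L. P\"aiv\"arinta, and E. Saksman, Inverse scattering problem for a two dimensional random potential, Comm. Math. Phys. 279 (2008).

\bibitem{LLM} J. Li, H. Liu, and S. Ma, Determining a random Schr\"odinger operator: both potential and source are random, Comm. Math. Phys. 381 (2021).

\bibitem{LL} P. Li and Z. Li, An inverse random source problem for the fractional Helmholtz equation, arXiv:2602.19559.

\bibitem{ORS1} L. Oksanen, Rakesh, and M. Salo, Rigidity in the Lorentzian Calder\'on problem with formally determined data, arXiv:2409.18604.

\bibitem{ORS2} L. Oksanen, Rakesh, and M. Salo, Semiglobal uniqueness for the Lorentzian Calder\'on problem, arXiv:2608.13116.

\bibitem{OS} L. Oksanen and M. Sarkkinen, Counterexamples to the Lorentzian Calder\'on problem, arXiv:2604.20320.

\bibitem{ONeill} B. O'Neill, Semi-Riemannian Geometry, Academic Press, 1983.

\bibitem{Stefanov} P. Stefanov, Uniqueness of the multi-dimensional inverse scattering problem for time dependent potentials, Math. Z. 201 (1989).

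\bibitem{SdH} C. C. Stolk and M. V. de Hoop, Microlocal analysis of seismic inverse scattering in anisotropic elastic media, Comm. Pure Appl. Math. 55 (2002).

\bibitem{Strohmaier} A. Strohmaier, On the local structure of the Klein--Gordon field on curved spacetimes, Lett. Math. Phys. 54 (2000).

\bibitem{Tataru} D. Tataru, Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem, Comm. Partial Differential Equations 20 (1995).

\bibitem{ZDJ} Y. Zheng, Z. Duan, and S. Jing, Time-dependent potential recovery from local data on conformally transversally anisotropic manifolds, arXiv:2608.09161.

\bibitem{Zworski} M. Zworski, Semiclassical Analysis, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
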